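\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{Hthm}{Theorem H\hspace{-0.1cm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\St}{\tilde S}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\II}{I\!I}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Flippable tilings without symmetry]{Flippable tilings without symmetry, and rigidity of convex surfaces in anti-de Sitter spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fillastre and Schlenker proved that a symmetric flippable tiling of a closed hyperbolic surface is determined by the cone metric obtained by gluing its black faces. We remove the symmetry hypothesis. Any flippable tiling is determined by this cone metric and the underlying hyperbolic metric, and two tilings whose flips exchange their underlying metrics are determined by their two cone metrics. These are special cases of two theorems on convex surfaces, of arbitrary regularity, in globally hyperbolic anti-de Sitter 3-manifolds. Every locally CAT($-1$) metric is induced on a future-convex Cauchy surface in a unique spacetime with given left metric. Every pair of such metrics is induced on a future-convex and a past-convex Cauchy surface in a unique spacetime. In particular, as conjectured by Mess, such a spacetime is determined by the induced metrics on the boundary of its convex core.
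\end{abstract}

\maketitle

\section{Introduction}

A flippable tiling of a hyperbolic surface is a tiling by black and white polygons which can be slid along the edges so as to tile a second hyperbolic surface. Fillastre and Schlenker \cite{FS} introduced these tilings as a polyhedral counterpart of earthquakes. The black tiles alone can be glued to a surface with cone singularities, and it is natural to ask how much of the tiling this surface remembers. The answer was given in \cite{FS} for tilings whose flip does not change the hyperbolic metric. We give it here in general.

The question is really one about convex surfaces in the anti-de Sitter (AdS) space, and the arguments do not need these surfaces to be polyhedral. We therefore treat polyhedral, pleated and smooth surfaces, and everything in between, at the same time.

Throughout, $S$ is a closed oriented surface of genus at least $2$, $\Gamma=\pi_1(S)$, and $\cT$ is the Teichm\"uller space of $S$.

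\subsection{Flippable tilings and their black metrics}

In a flippable tiling the faces are convex polygons. Each side of each edge is occupied by one black and one white face. They come in opposite orders on the two sides, and the two black segments have the same length. There are two mirror types, called right and left. The \emph{flip} exchanges the order along every edge and produces a tiling of another hyperbolic surface; the tiling is \emph{symmetric} if the two surfaces define the same point of $\cT$. Gluing the black faces gives the \emph{black metric}, a hyperbolic metric on $S$ with cone angles larger than $2\pi$, defined up to isotopy. See \cite[Section 1]{FS} for details.

According to \cite[Theorem H4]{FS}, each such cone metric is the black metric of exactly one symmetric tiling of a given type. Without symmetry the following holds.

\begin{Hthm}\label{H1}
Two right flippable tilings of the same hyperbolic surface $(S,h)$ with isotopic black metrics are equal.
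\end{Hthm}

\begin{Hthm}\label{H2}
Let $T_1,T_2$ be right flippable tilings of $(S,h_1)$ and $(S,h_2)$. Suppose that the flip of $T_1$ tiles $(S,h_2)$ and that the flip of $T_2$ tiles $(S,h_1)$. Then $h_1,h_2,T_1,T_2$ are determined, up to isotopy, by the black metrics of $T_1$ and $T_2$.
\end{Hthm}

The case $T_1=T_2$ is the uniqueness statement of \cite{FS}. The proofs are in Section~\ref{ssc:tilings}. For existence one has to go beyond tilings with finitely many faces, as we do next.

\subsection{Convex surfaces in AdS spacetimes}

By a \emph{spacetime} we mean a marked, globally hyperbolic, maximal AdS 3-manifold with Cauchy surface $S$. Mess \cite{Mes} showed that spacetimes are parameterized by their left and right metrics $(h_l,h_r)\in\cT\times\cT$. By a \emph{CAT($-1$) metric} we mean a locally CAT($-1$) length metric on $S$ inducing its topology. Examples are hyperbolic metrics, black metrics, and Riemannian metrics of curvature at most $-1$. These metrics carry the topology of uniform convergence. All embeddings are compatible with the marking.

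\begin{thm}\label{tm:one}
Let $d$ be a CAT($-1$) metric and let $h\in\cT$. There is a unique spacetime with left metric $h$ into which $(S,d)$ embeds isometrically as a future-convex Cauchy surface. The embedding is unique, and the spacetime and the embedding depend continuously on $(h,d)$.
\end{thm}

\begin{thm}\label{tm:two}
Let $d^+,d^-$ be CAT($-1$) metrics. There is a unique spacetime into which $(S,d^+)$ and $(S,d^-)$ embed isometrically as a future-convex and a past-convex Cauchy surface, respectively. The embeddings are unique.
\end{thm}

\begin{cor}[Mess's conjecture]\label{cr:mess}
A spacetime is determined by the hyperbolic metrics induced on the two boundary components of its convex core.
\end{cor}

\begin{cor}\label{cr:fuchs}
Every CAT($-1$) metric is induced on a unique future-convex Cauchy surface in a unique Fuchsian spacetime.
\end{cor}

Theorem~\ref{tm:one} is proved in Sections~\ref{sc:unique} and~\ref{sc:exist}, the other statements in Sections~\ref{sc:first} and~\ref{sc:proofs}.

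\subsection{Earlier results}

For smooth metrics of curvature $K<-1$, existence in both theorems is due to Tamburelli \cite{Tam}. Uniqueness is due to Chen and Schlenker \cite{CS} for Theorem~\ref{tm:one}, and to Prosanov, Schlenker and Smith \cite{PSS} for Theorem~\ref{tm:two}. We use these results.

For cone metrics, Prosanov \cite{Pro} proved existence in both theorems, and uniqueness when the metrics are sufficiently small. He conjectured that uniqueness in Theorem~\ref{tm:one} holds for all cone metrics. His surfaces may be bent along a lamination in addition to their edges. By Theorem~\ref{tm:one}, when this happens there is no flippable tiling of the corresponding type with the given data. We do not characterize the pairs $(h,d)$ for which it happens.

For hyperbolic $d$, Theorem~\ref{tm:one} amounts to the earthquake theorem \cite{Mes}. Diallo \cite{Dia} proved that every pair of hyperbolic metrics occurs in Corollary~\ref{cr:mess}. Mess's companion conjecture on bending laminations was proved in \cite{PSS}. The analog of Corollary~\ref{cr:mess} for hyperbolic 3-manifolds was recently obtained by Dular and Schlenker \cite{DS}, by a different method. Corollary~\ref{cr:fuchs} was known for smooth metrics \cite{LS} and for cone metrics \cite{Fil}, and its existence part is due to Labeni \cite{Lab}. Theorem~\ref{tm:two} answers a question raised in \cite{BS}.

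\subsection{About the proofs}

Uniqueness in Theorem~\ref{tm:one} comes from two integral formulas, in the spirit of Herglotz's proof of the rigidity of ovaloids. They are \emph{linear} in the second fundamental forms, and so they still make sense when these are measures.

Theorem~\ref{tm:one} then allows us to approximate any convex surface by smooth ones with prescribed metric and left holonomy. To deduce Theorem~\ref{tm:two} from its smooth case, we need infinitesimal rigidity to hold \emph{uniformly} along such approximations. We start from Vekua's count of the zeros of a bending field \cite{Vek}. The idea of using it in AdS, by extending the field to the limit curve and making it non-zero there, is due to \cite{PSS}; we reprove what we need in Sections~\ref{ssc:auto} and~\ref{ssc:count}. The passage to the limit, in Section~\ref{ssc:limit}, is new.

\section{Convex surfaces in the AdS space}

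\subsection{The matrix model}

We identify $\R^{2,2}$ with the real $2\times2$ matrices, with $\ip xx=-\det x$, so that $AdS_3=G=SL(2,\R)$. We write $|x|=|\ip xx|^{1/2}$. A pair $(a,b)\in G\times G$ acts by $x\mapsto axb^{-1}$, and a Killing field $(a,b)\in\g\times\g$ by $x\mapsto ax-xb$.

For $u,v\in\g$ we have $uv=\ip uv+u\times v$, where $u\times v=\frac12[u,v]$, and $\ip{u\times v}w$ is alternating. The hyperbolic plane $H^2$ is the sheet of $\{\ip nn=-1\}\subset\g$ through $o=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and its points are future-directed. On $n^\perp=T_nH^2$ the map $u\mapsto nu=n\times u$ is a rotation by $\pi/2$, which orients $H^2$.

\begin{lemma}\label{lm:alg}
Let $m,n\in H^2$ be at distance $r$, and let $u\in m^\perp$, $v\in n^\perp$ with $|u|=|v|$. Then
$$\ip{mu}{n\times u}=|u|^2\cosh r,\qquad \ip uv\le|u|^2\cosh r,$$
and equality in the second formula implies $mu=nv$.
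\end{lemma}

\begin{proof}
For the first formula, expand $n$ in the basis $m,u,mu$. For the second, let $t,t'$ be the unit tangent vectors at $m,n$ of an oriented geodesic through both, and let $s=mt=nt'$. If $u=\alpha t+\beta s$ and $v=\alpha't'+\beta's$, then $\ip uv=\alpha\alpha'\cosh r+\beta\beta'$. Equality forces $\alpha=\alpha'$ and $\beta=\beta'$, with $\beta=0$ if $r>0$.
\end{proof}

\subsection{Convex equivariant surfaces}\label{ssc:convex}

Let $E\in G$, and let $(E_1,E_2,E_0)$ be an orthonormal basis of $T_EG$ with $E_0$ future-directed and $E_2=E_0E^{-1}E_1$. The \emph{affine chart} centered at $E$ sends $(y,z)\in\R^2\times\R$ to the positive multiple of $E+y_1E_1+y_2E_2+zE_0$ lying in $G$. The vertical lines over $|y|<1$ are time-like.

\begin{defi}
A \emph{convex equivariant surface} is a pair $(f,\rho)$ with the following properties.
\begin{itemize}
\item $\rho$ is a representation of $\Gamma$ in $(G\times G)/\pm1$ whose projections $\rho_l,\rho_r$ to $PSL(2,\R)$ are the holonomies of some $h_l,h_r\in\cT$, and $f:\St\to G$ is continuous and $\rho$-equivariant.
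\item In an affine chart centered at $f(x)$, a neighborhood of any $x\in\St$ is mapped homeomorphically onto the graph of a convex function $u(y)$, all of whose support planes are space-like. The coordinate $y$, called a \emph{graph chart}, preserves the orientation.
\end{itemize}
The future unit normals of the support planes are the \emph{support normals}. The \emph{induced metric} $d_f$ is the infimum of $\int|(f\circ\alpha)'|$ over the paths $\alpha$ that are Lipschitz in graph charts.
\end{defi}

We use the following standard facts \cite{Mes,BBZ,BS}. These surfaces are the lifts of the future-convex Cauchy surfaces of the spacetime with metrics $(h_l,h_r)$. For all $x,x'$ and every support normal $N$,
\begin{equation}\label{eq:global}
\ip{f(x)}{f(x')}\le-1,\qquad \ip N{f(x')}\le0 .
\end{equation}
Each $\eta\in\partial\Gamma$ determines, through $\rho_l$ and $\rho_r$, points $\eta_l,\eta_r\in\partial H^2=\R P^1$. Some non-zero matrix with image $\eta_l$ and kernel $\eta_r$ is a limit of positive multiples of points of $f(\St)$. Finally, $x\mapsto x^{-1}$ exchanges left with right, and future with past.

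In a graph chart, $f$ is a positive multiple of $F=E+y_1E_1+y_2E_2+u(y)E_0$. Each subgradient $q\in\partial u(y)$ gives a support normal $N_q$, which is a positive multiple of a vector affine in $q$. Let $L_q$ be the expression of $df$ with $\nabla u$ replaced by $q$; it maps $\R^2$ isomorphically onto $\{f,N_q\}^\perp$. Since $L_qX-L_{q'}X$ is a positive multiple of $((q-q')\cdot X)E_0$ modulo $f$,
\begin{equation}\label{eq:NL}
\ip{N_{q'}}{L_qX}=\lambda_{q'}\,(q'-q)\cdot X,\qquad \lambda_{q'}>0 .
\end{equation}
If $f$ has a two-sided derivative in the direction $X$, this derivative equals $L_qX$ for all $q\in\partial u(y)$. The support normals are locally bounded and form a closed set, so graph charts are locally bi-Lipschitz for $d_f$.

\begin{lemma}\label{lm:speed}
Let $\alpha$ be a Lipschitz path in $\St$. For almost every $t$, the vector $w=(f\circ\alpha)'(t)$ is orthogonal to all support normals at $\alpha(t)$, and $|w|$ is the metric speed of $\alpha$ for $d_f$.
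\end{lemma}

\begin{proof}
For a support normal $N$ at $\alpha(t)$, the function $\ip N{f\circ\alpha}$ has a maximum at $t$, which gives the first claim. The speed is at most $|w|$ almost everywhere, by definition of $d_f$. Conversely, the projection of $w$ on a space-like plane $\{f(x),N\}^\perp$ has squared norm $|w|^2+\ip w{f(x)}^2+\ip wN^2$. This tends to $|w|^2$ as $x\to\alpha(t)$, uniformly in the support normal $N$ at $x$. So $\ip wf$ is $(|w|+\epsilon)$-Lipschitz for $d_f$ near $\alpha(t)$, and the speed is at least $|w|$.
\end{proof}

\subsection{Smooth surfaces}

We call a metric \emph{smooth} if it is Riemannian, for some smooth structure on $S$, with curvature $K<-1$. We call a convex equivariant surface \emph{smooth} if $f$ is a smooth immersion with positive definite shape operator $B$. Then
\begin{equation}\label{eq:gauss}
dN=df\circ B,\qquad \nabla df=I\,f+\II\,N,\qquad K=-1-\det B .
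\end{equation}
Let $J$ be the rotation by $\pi/2$, and set
$$\omega=df\,f^{-1},\qquad n=Nf^{-1},\qquad n_r=f^{-1}N .$$
The maps $n$ and $n_r$, with values in $H^2$, are the left and right Gauss maps \cite{Mes,KS}. They are equivariant under $\rho_l$ and $\rho_r$. We have $\omega\circ J=n\omega$ and
\begin{equation}\label{eq:dn}
dn=\omega\circ(B-J),\qquad dn_r=f^{-1}\big(\omega\circ(B+J)\big)f ,
\end{equation}
so both are orientation-preserving diffeomorphisms from $\St$ to $H^2$.

\begin{thm}[\cite{Tam,CS}]\label{tm:CS}
Let $d$ be a smooth metric. The smooth convex equivariant surfaces with induced metric $d$, up to global isometries, form a smooth manifold, on which $B$ depends smoothly. Each of the maps $h_l$, $h_r$ is a diffeomorphism from this manifold to $\cT$.
\end{thm}

\begin{thm}[\cite{Tam,PSS}]\label{tm:PSS}
Given smooth metrics $d^+,d^-$, exactly one spacetime contains smooth Cauchy surfaces, strongly future-convex and strongly past-convex respectively, with these induced metrics.
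\end{thm}

\begin{thm}[\cite{CHRT}, see also \cite{Lab}]\label{tm:approx}
Every CAT($-1$) metric on $S$ is a uniform limit of smooth metrics.
\end{thm}

(In \cite{CHRT} the curvature is $\le-1$, and one rescales slightly.) If length metrics $d_k$ converge uniformly to $d$ on $S$, cutting paths into short pieces shows that their lifts satisfy $|d_k-d|\le\epsilon_k(1+d)$ on $\St$, with $\epsilon_k\to0$.

\section{Uniqueness when the left metric is given}\label{sc:unique}

\subsection{Functions of bounded variation and Lipschitz forms}

We refer to \cite{AFP} for $BV$ functions. For a bounded $BV$ function $v$ on a plane domain, let $\bar v$ be the mean of its upper and lower approximate limits. Outside an $\cH^1$-null set, $\bar v$ is the approximate limit of $v$, or the mean of its two traces on the jump set. We have $D(vv')=\bar v\,Dv'+\bar v'Dv$, see \cite[Example 3.97]{AFP}.

For a Lipschitz function $\varphi$, let $\{v,\varphi\}$ be the distribution $d(v\,d\varphi)$. The class $BV$, the function $\bar v$ and $\{v,\varphi\}$ are invariant under orientation-preserving bi-Lipschitz changes of coordinates. For vector-valued $v$ and $\varphi$ we work componentwise, so that $\{v,\varphi\}$ has values in the tensor product. This is Anzellotti's pairing \cite{Anz}, and the next lemma is an elementary case of results in \cite{AM}.

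\begin{lemma}\label{lm:pair}
Write $Dv=(\theta_1,\theta_2)|Dv|$ and $\vec t=(-\theta_2,\theta_1)$.
\begin{enumerate}
\item Suppose that a Borel property of a point and a direction holds at almost every point of every $C^1$ arc, with the tangent direction. Then it holds at $|Dv|$-almost every point, with the direction $\vec t$.
\item $\varphi$ has a two-sided derivative along $\vec t$ at $|Dv|$-almost every point, and $\{v,\varphi\}=(\partial_{\vec t}\,\varphi)\,|Dv|$.
\item $\{vv',\varphi\}=\bar v\{v',\varphi\}+\bar v'\{v,\varphi\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the coarea formula, $|Dv|$ is the integral over $s$ of the length measures on the reduced boundaries of $\{v>s\}$. For almost every $s$ this boundary is covered, up to a null set, by countably many $C^1$ arcs, tangent to $\vec t$ almost everywhere on it. This proves (1). It also gives the first part of (2), because the derivative of a Lipschitz function along a $C^1$ arc is a directional derivative.

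Let $\varphi_\epsilon$ be mollifications of $\varphi$. On each arc, $\partial_{\vec t}\,\varphi_\epsilon$ is bounded and converges weak-$*$ to $\partial_{\vec t}\,\varphi$. By dominated convergence, $Dv\wedge d\varphi_\epsilon\to(\partial_{\vec t}\,\varphi)|Dv|$ against every bounded Borel function with compact support. This gives (2), and (3) follows from the product rule.
\end{proof}

\subsection{The derivative of the Gauss map}

Let $f_1,f_2$ be convex equivariant surfaces with the same induced metric. Their graph charts together form an oriented bi-Lipschitz atlas of $\St$. The normals $N_i$ are defined almost everywhere and are locally $BV$, being smooth functions of $(y,u,\nabla u)$. Define $\omega_i$ and $n_i$ as above.

By Lemma~\ref{lm:speed}, $df_1$ and $df_2$ induce the same scalar product almost everywhere. Let $dA$ be its area form, $X$ a measurable unit vector field, and $e_i=\omega_i(X)$. Then $\omega_i(JX)=n_ie_i$, and $d\omega_i=\omega_i\wedge\omega_i=-2n_i\,dA$.

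Outside an $\cH^1$-null set, $\bar N_i$ is the mean of two support normals. So $\hat N_i=\bar N_i/|\bar N_i|$ is a support normal. We set $\hat n_i=\hat N_if_i^{-1}=\bar n_i/|\bar n_i|$.

For a bounded $BV$ map $Y$ with values in $\g$, let $DY\wedge\omega_j$ be the $\g\otimes\g$-valued measure obtained from $\{Y,f_j\}$ by multiplying the second factor on the right by $f_j^{-1}$. Denoting by $\tr$ the contraction with $\ip\cdot\cdot$, Lemma~\ref{lm:pair}(3) gives
\begin{equation}\label{eq:leib}
d\ip Y{\omega_j}=\tr(DY\wedge\omega_j)-2\ip Y{n_j}\,dA .
\end{equation}

\begin{lemma}\label{lm:struct}
In a graph chart of $f_1$, let $\mu=|DN_1|$. For $j=1,2$,
$$Dn_1\wedge\omega_j=T_j\,\mu-(e_1\otimes e_j+n_1e_1\otimes n_je_j)\,dA ,$$
where at $\mu$-almost every point there are vectors $w_1,w_2\in\hat n_1^\perp$ and a linear isometry $R:\hat n_1^\perp\to\hat n_2^\perp$ with
$$T_1=-\sum_i\hat n_1w_i\otimes w_i,\qquad T_2=-\sum_i\hat n_1w_i\otimes Rw_i .$$
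\end{lemma}

\begin{proof}
Apply the product rule to $n_1=N_1f_1^{-1}$. The derivative of $f_1^{-1}$ contributes $-n_1\omega_1\wedge\omega_j$, which is the term in $dA$. So $T_j$ is the density of $\{N_1,f_j\}$, with its two factors multiplied by $f_1^{-1}$ and $f_j^{-1}$.

We first compute $T_1$, dropping the index $1$. Write $\hat N=N_q$ and $L=L_q$. From $\ip NN=-1$ and $\ip Nf=0$ we get $\ip{DN}{\bar N}=\ip{DN}f=0$. So the density of $DN$ is $L\circ B$ for some endomorphism $B$ of $\R^2$. We claim that the bilinear form $\ip{DN}L$ is symmetric and non-negative.

Off the jump set of $\nabla u$, the product rule applied to $\ip N{\partial_kF}=0$ gives $\ip{DN}L=\lambda_qD^2u$. On the jump set, with unit normal $\nu$, we have $DN=(N_{q^+}-N_{q^-})\otimes\nu\,\cH^1$. Here $q^+-q^-$ is a positive multiple of $\nu$, because $D^2u$ is symmetric and non-negative, and $q$ lies on the segment $[q^-,q^+]$. By \eqref{eq:NL}, $\ip{N_{q^+}-N_{q^-}}{L\,\cdot}$ is a positive multiple of $\nu$. The claim follows.

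Thus $B$ has a positive eigenbasis $X_1,X_2$, orthonormal for $L^*\ip\cdot\cdot$, with eigenvalues $k_1,k_2\ge0$. By Lemma~\ref{lm:pair}(2), $\{N,f\}=DN\wedge L$, whose density is a positive multiple of $k_1LX_1\otimes LX_2-k_2LX_2\otimes LX_1$. Since $(LX_2)f^{-1}=\hat n\,(LX_1)f^{-1}$, this gives the formula for $T_1$.

Now let $\ell$ be a linear form on $\R^{2,2}$. By Lemmas~\ref{lm:speed} and~\ref{lm:pair}, at $\mu$-almost every point the densities of $\{\ell(N_1),f_1\}$ and $\{\ell(N_1),f_2\}$ have the same norm, and are orthogonal to $f_1,\hat N_1$ and to $f_2,\hat N_2$ respectively. They are linear in $\ell$, so outside one null set this holds for all $\ell$. Hence $T_2=(1\otimes R)T_1$ for some isometry $R$.
\end{proof}

\subsection{Two integral formulas}

\begin{prop}\label{pr:unique}
If two convex equivariant surfaces $f_1,f_2$ have the same induced metric and the same left representation, then $f_2=f_1g$ for some $g\in G$.
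\end{prop}

\begin{proof}
The forms $n_i$ and $\omega_i$ are equivariant under the same representation. So the bounded 1-forms
$$\sigma=\ip{n_1\times n_2}{\omega_2-\omega_1},\qquad \sigma'=\ip{n_1}{\omega_2}$$
descend to $S$. By \eqref{eq:leib} their differentials are measures, and a Lipschitz partition of unity shows that both have total mass zero. Let $r$ be the distance between $\hat n_1$ and $\hat n_2$.

Since $n_1\times n_2$ is orthogonal to $n_1$ and $n_2$, formula \eqref{eq:leib} and the product rule give $d\sigma=\Theta_{12}+\Theta_{21}$. Here $\Theta_{12}$ is the image of $Dn_1\wedge\omega_2-Dn_1\wedge\omega_1$ under the contraction $a\otimes b\mapsto\ip a{\bar n_2\times b}$, and $\Theta_{21}$ is obtained by exchanging the indices. By Lemmas~\ref{lm:struct} and~\ref{lm:alg},
$$\Theta_{12}=|\bar n_2|\sum_i\Big(|w_i|^2\cosh r-\ip{\hat n_1w_i}{\hat n_2Rw_i}\Big)\mu+\Big(\ip{n_1e_1}{e_2}-\ip{e_1}{n_2e_2}\Big)dA .$$
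The second term changes sign when the indices are exchanged, so it cancels in $d\sigma$. The first term is non-negative by Lemma~\ref{lm:alg}, and so is its counterpart in $\Theta_{21}$. Both therefore vanish. The equality case of Lemma~\ref{lm:alg} gives $Rw_i=w_i$ at $\mu$-almost every point.

It follows that $\tr T_2=0$, and \eqref{eq:leib} becomes
$$d\sigma'=\Big(\cosh r-\ip{e_1}{e_2}\Big)dA+\Big(\cosh r-\ip{n_1e_1}{n_2e_2}\Big)dA .$$
Again both terms are non-negative, so they vanish, and Lemma~\ref{lm:alg} gives $n_1e_1=n_2e_2$ and $e_1=e_2$. Thus $\omega_1=\omega_2$ almost everywhere, and the locally Lipschitz map $f_1^{-1}f_2$ is constant.
\end{proof}

\section{Existence when the left metric is given}\label{sc:exist}

\subsection{Geodesics on smooth surfaces}

The second point below is a form of Liberman's lemma.

\begin{lemma}\label{lm:lib}
Let $(f,\rho)$ be smooth, with induced metric $d$.
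\begin{enumerate}
\item $-\ip{f(x)}{f(x')}\ge\cosh d(x,x')$.
\item Along a unit speed geodesic $\alpha$, the function $\ip{\omega(\alpha')}\xi$ is non-increasing for every future causal $\xi\in\g$.
\item Let $X$ be a unit tangent vector, let $\eta\in\partial\Gamma$ be the endpoint of its geodesic ray, and let $\xi$ be a future null vector representing $\eta_l$. Then $\ip{\omega(X)}\xi\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a geodesic $\alpha$ from $x$, the function $w=-\ip{f(x)}{f\circ\alpha}$ satisfies $w''\ge w$ by \eqref{eq:global} and \eqref{eq:gauss}, with $w(0)=1$ and $w'(0)=0$. This gives (1). Point (2) holds because $(\omega(\alpha'))'=\II(\alpha',\alpha')\,n$.

For (3), suppose first that $X$ is tangent to the axis of $\gamma\in\Gamma$, in the direction of translation. Then $\rho_l(\gamma)\xi=\lambda\xi$ with $\lambda>1$. Applying (2) over one period gives $\lambda^{-1}\ip{\omega(X)}\xi\le\ip{\omega(X)}\xi$, as required. Such vectors $X$ are dense.
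\end{proof}

\subsection{Compactness}

Fix $x_0\in\St$.

\begin{prop}\label{pr:compact}
Let $(f_k,\rho_k)$ be smooth, with $f_k(x_0)=1$. Suppose that the induced metrics $d_k$ converge to a CAT($-1$) metric $d$, and that $\rho_{k,l}$ converges to the holonomy $\rho_l$ of a point of $\cT$. Then the normals $N_k$ are uniformly bounded on compact sets. A subsequence converges, locally uniformly, to a convex equivariant surface with left representation $\rho_l$ and induced metric $d$.
\end{prop}

\begin{proof}
We first bound $n_k$. Suppose that $n_k(x_k)\to\xi_0\in\partial H^2$ with $x_k$ in a compact set. The spaces $(\St,d_k)$ are CAT($-1$), and equivariantly quasi-isometric to $H^2$ with uniform constants. By the Morse lemma, two rays from $x_k$ whose endpoints lie in a short arc $A$ around $\xi_0$ stay at bounded distance for a long time. By comparison with $H^2$, we can choose $A$ so that any two such rays make an angle less than $\pi/2$, for all $k$.

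Seen from $n_k(x_k)$, the complement of $A$ lies within an angle $o(1)$ of some unit vector $u_k$. Suppose that $\omega_k(X)$ makes an angle at most $\pi/3$ with $-u_k$. By Lemma~\ref{lm:lib}(3), the endpoint of the ray of $X$ is seen at an angle at least $\pi/6$ from $u_k$, so it lies in $A$ for large $k$. These vectors $X$ fill an angle $2\pi/3$, a contradiction.

So $n_k$ is locally uniformly bounded, and hence so is $\omega_k$ on unit vectors. Therefore $f_k$ and $N_k=n_kf_k$ are locally uniformly bounded, and the $f_k$ are locally uniformly Lipschitz for $d_k$. A subsequence converges to a map $f$. The representations $\rho_{k,r}(\gamma)=\pm f_k(\gamma x_0)^{-1}\rho_{k,l}(\gamma)$ converge as well, and the limit is a holonomy because holonomies form a closed set of representations.

By Lemma~\ref{lm:lib}(1),
\begin{equation}\label{eq:chord}
\ip{f(x)-f(x')}{f(x)-f(x')}\ge2\cosh d(x,x')-2\ge d(x,x')^2 .
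\end{equation}
So near the center of an affine chart the vertical projection of $f$ is injective, and $f$ is a graph by invariance of domain. Over a smaller disk, $f_k$ is the graph of a convex function $u_k$, and $u_k\to u$. So $u$ is convex, and the orientation condition passes to the limit. Each subgradient of $u$ is a limit of gradients of the $u_k$, so the support planes are space-like, the $N_k$ being bounded.

Inequality \eqref{eq:chord} gives $d\le d_f$. Conversely, let $\alpha_k$ be the $d_k$-geodesic from $x$ to $x'$. By Lemma~\ref{lm:lib}(2) and Helly's theorem, along a subsequence $\alpha_k\to\alpha$ and $(f_k\circ\alpha_k)'$ converges pointwise and boundedly. So $f\circ\alpha$ has unit speed and length $d(x,x')$, and $d_f\le d$.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:one}}

Existence follows from Theorems~\ref{tm:approx} and~\ref{tm:CS} and Proposition~\ref{pr:compact}. Uniqueness is Proposition~\ref{pr:unique}. By uniqueness, the whole sequence converges in Proposition~\ref{pr:compact}. This is continuity along sequences of smooth metrics, and a diagonal argument extends it to all sequences. \qed

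\medskip
Let $\Psi_d(h)$ be the right metric of the spacetime given by Theorem~\ref{tm:one}. Let $s=\mathrm{diag}(1,-1)$. The isometry $x\mapsto sx^{-1}s$ preserves the time orientation and exchanges left and right, at the cost of reversing the orientation of $S$. So Theorem~\ref{tm:one} also holds with the right metric prescribed. Hence $\Psi_d$ is a homeomorphism of $\cT$, and both $\Psi_d(h)$ and $\Psi_d^{-1}(h)$ are continuous in $(h,d)$.

\section{First-order deformations}\label{sc:first}

\subsection{Automorphic maps}\label{ssc:auto}

Let $\varrho$ be the holonomy of a point of $\cT$, and $c:\Gamma\to\g$ a cocycle for its adjoint action. A smooth map $a:H^2\to\g$ is \emph{automorphic} if $a(\varrho(\gamma)y)=\varrho(\gamma)\cdot a(y)+c(\gamma)$. We use polar coordinates $(t,\xi)$ centered at $o$. We denote by $\mathsf r$ the outward unit radial field, and by $a^\top$ the projection of $a(y)$ on $T_yH^2$.

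\begin{lemma}\label{lm:auto}
There is a continuous function $\beta$ on $\partial H^2$ such that, as $t\to\infty$,
$$\ip{a(y)}y=\tfrac12e^t\beta(\xi)+O(1),\qquad a^\top(y)=\tfrac12e^t\beta(\xi)\,\mathsf r+O(t),$$
uniformly in $\xi$, the last error being measured in $T_yH^2$. The function $\beta$ depends only on $(\varrho,c)$, and does so continuously. It has modulus of continuity $C\delta\log(1/\delta)$. Adding the constant $so$ to $a$, with $s\in\R$, subtracts $s$ from $\beta$.
\end{lemma}

\begin{proof}
Write $\xi=o+u$ with $u$ a unit vector of $T_oH^2$, and let $y_t=\cosh t\,o+\sinh t\,u$. The form $da$ is equivariant, so it is bounded in the frame $(y_t,y_t',ou)$. Since $o\pm u=e^{\mp t}(y_t\pm y_t')$, integration along the ray gives
$$\ip{a(y_t)}{\xi}=\beta(\xi)+O(e^{-t}),\qquad \ip{a(y_t)}{o-u}=O(e^t),\qquad \ip{a(y_t)}{ou}=O(t).$$
This defines $\beta$ and proves the two expansions and the last claim. If $|\tilde\xi-\xi|\le e^{-t}$, then $\tilde y_t$ is at bounded distance from $y_t$, and $\tilde\xi-\xi=O(e^{-t})\,ou+O(e^{-2t})\,u$. Hence $\beta(\tilde\xi)-\beta(\xi)=O(te^{-t})$.

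Two automorphic maps with the same $(\varrho,c)$ differ by an equivariant map, which is bounded in the moving frame, so they give the same $\beta$. We may thus take
$$a(y)=\sum_\gamma\chi(\varrho(\gamma)^{-1}y)\,c(\gamma)\Big/\sum_\gamma\chi(\varrho(\gamma)^{-1}y),$$
with $\chi\ge0$ a fixed bump function of large support. The estimates are then locally uniform in $(\varrho,c)$, which gives continuity.
\end{proof}

Given $\rho=(\rho_l,\rho_r)$ and a cocycle $c=(c_l,c_r)$, we call the loop
$$\partial\Gamma\to\R^2,\qquad \eta\mapsto(\beta_l(\eta_l),\beta_r(\eta_r)),$$
the \emph{boundary curve} of $c$. It depends continuously on $(\rho,c)$. \emph{Its image has zero area.} Indeed, $\partial\Gamma$ can be cut into $O(m)$ arcs whose left and right images both have length at most $1/m$, and each of them is mapped into a square of side $O(\log m/m)$.

\subsection{Counting zeros}\label{ssc:count}

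Let $(f,\rho)$ be smooth. Consider a smooth one-parameter family of smooth surfaces through $f$, all with the same induced metric, and denote derivatives in the parameter by dots. At each point there is a unique Killing field $\tau=(a,b)$ with
$$\dot f=\tau f,\qquad d\dot f=\tau\,df,\qquad \dot N=\tau N .$$
We call $\tau$ a \emph{bending} of $f$. The maps $a\circ n^{-1}$ and $b\circ n_r^{-1}$ are automorphic for the cocycle $c=\dot\rho\rho^{-1}$. If $\kappa$ is a constant Killing field, then $\tau-\kappa$ is again a bending. We set
$$\zeta=\ip{\tau f}{df},\qquad \phi_l=\ip an,\qquad \phi_r=\ip b{n_r}.$$
A direct computation gives $\ip{\tau f}N=\phi_l-\phi_r$, and $\ip{\tau\,df(X)}{df(JX)}=-\phi_l-\phi_r$ for unit $X$. Since $d\tau\cdot f=0$, it follows from \eqref{eq:gauss} that
\begin{equation}\label{eq:zeta}
\nabla\zeta=-(\phi_l+\phi_r)\,dA+(\phi_l-\phi_r)\,\II .
\end{equation}
The determinant of this bilinear form is non-negative, so non-degenerate zeros of $\zeta$ have index $+1$.

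\begin{lemma}\label{lm:max}
$|\phi_l|\le\max|\beta_l|\cdot\cosh d(o,n)$ and $|\phi_r|\le\max|\beta_r|\cdot\cosh d(o,n_r)$.
\end{lemma}

\begin{proof}
Differentiating $d\tau\cdot f=0$ shows that $\ip{d\tau(X)df(Y)}{df(Z)}$ is symmetric in $X,Y$. It is also skew in $Y,Z$, so it vanishes. The two formulas preceding \eqref{eq:zeta}, applied to $d\tau(X)$, then give $\ip{da}n=0$. Moreover $db=f^{-1}da\,f$ and $d\tau\cdot N=df\circ\dot B$, whence $2\,da=\omega\circ J\dot B$. The Gauss equation gives $\tr(B^{-1}\dot B)=0$, so $\det\dot B\le0$.

View $\phi_l/\cosh d(o,n)$ as a function on the Klein disk. Since $\ip{da}n=0$, its Hessian is a positive multiple of $\ip{da}{dn}$, which has non-positive determinant by \eqref{eq:dn}. By Lemma~\ref{lm:auto} it extends continuously to the circle, with values $\beta_l$. Such a function attains its extrema on the boundary. The same argument applies to $\phi_r$.
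\end{proof}

\begin{lemma}\label{lm:count}
There is a universal sign $\varepsilon$ with the following property. Suppose that the boundary curve of a bending avoids the origin and has winding number $w$, and that all zeros of $\zeta$ are non-degenerate. Then $\zeta$ has exactly $1+\varepsilon w$ zeros in $\St$.
\end{lemma}

\begin{proof}
Let $(t_l,\xi_l)$ and $(t_r,\xi_r)$ be the polar coordinates of $n$ and $n_r$. Consider the unit vectors $r_1=\mathsf r(n)$ and $r_2=-f\,\mathsf r(n_r)f^{-1}$ of $n^\perp$. The image under $\omega$ of the vector dual to $\zeta$ is
\begin{equation}\label{eq:asym}
a^\top-fb^\top f^{-1}=\tfrac12e^{t_l}\beta_l(\xi_l)\,r_1+\tfrac12e^{t_r}\beta_r(\xi_r)\,r_2+O(t_l+t_r).
\end{equation}
The map $n_r\circ n^{-1}$ is an equivariant quasi-isometry. So at infinity $t_l$ and $t_r$ are comparable, and $(\xi_l,\xi_r)$ approaches the curve of pairs $(\eta_l,\eta_r)$.

We claim that, outside a compact set, the basis $(r_1,r_2)$ is uniformly non-degenerate, with an orientation $\varepsilon$ that does not depend on the surface. Move the point back to a compact fundamental domain. The origins then go to a pair $(\eta_l,\eta_r)$, along a subsequence. So it suffices to show that, for all $x$ and $\eta$, the angle at $n(x)$ between $\eta_l$ and $f(x)\eta_r$ is neither $0$ nor $\pi$ and has a fixed sign.

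Let $\hat\eta$ be the null matrix associated with $\eta$ in Section~\ref{ssc:convex}. By \eqref{eq:global}, $\ip f{\hat\eta}\le0$ and $\ip N{\hat\eta}\le0$ on $\St$. Both inequalities are strict. Otherwise we would be at a maximum, and as $B$ is invertible, $\hat\eta$ would be parallel to $N$ or to $f$. Now normalize by an isometry so that $f(x)=1$ and $N(x)=o$, and write $\hat\eta=u\det(v,\cdot)$, where $u,v\in\R^2$ span $\eta_l,\eta_r$. The two inequalities read $\det(v,u)>0>v\cdot u$. The angle in question is twice the Euclidean angle between $v$ and $u$, and the claim follows.

Hence the error in \eqref{eq:asym} is negligible, and $\zeta$ has no zero near infinity. Along a large circle $t_l=\mathrm{const}$, the vector $r_1$ turns once, and the coefficients in \eqref{eq:asym} form a loop homotopic to the boundary curve. The sum of the indices is therefore $1+\varepsilon w$.
\end{proof}

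\subsection{Passing to the limit}\label{ssc:limit}

\begin{prop}\label{pr:trans}
Let $f_k$ and $g_k$ be smooth convex equivariant surfaces, with locally uniformly bounded normals. Suppose that they converge to convex equivariant surfaces $f$ and $g$, with holonomies converging to $(\rho_l,\rho_r)$ and $(\rho_r,\rho_l)$. Suppose that they have bendings whose cocycles converge to $c=(c_l,c_r)$ and to $(c_r,c_l)$. If $f$ is not totally geodesic, then $c$ is a coboundary.
\end{prop}

\begin{proof}
Let $\tau_k$ be the bending of $f_k$ and $c_k$ its cocycle. For a Killing field $\kappa$, let $\zeta_k^\kappa$ be the 1-form of $\tau_k-\kappa$. Say that $\kappa$ is \emph{stable} in an open set $U\subset\St$ if, for some neighborhood $V$ of $\kappa$ and all large $k$, each $\zeta_k^{\kappa'}$ with $\kappa'\in V$ vanishes somewhere in $U$. This is an open condition on $\kappa$. We pass to subsequences freely.

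\smallskip\emph{Step 1: no $\kappa$ is stable in three disjoint open sets.}
Suppose otherwise. The boundary curve has zero area, and it can be translated by changing $\kappa$. So we may assume that the limit of the boundary curves of $\tau_k-\kappa$ avoids the origin. Let $w$ be its winding number. For large $k$ and $\kappa'$ near $\kappa$, the boundary curve of $\tau_k-\kappa'$ has winding number $w$. Subtracting $\kappa'$, with its components exchanged, from the bending of $g_k$ gives a boundary curve of winding number $-w$. By Sard's theorem we can choose $\kappa'$ so that both 1-forms have only non-degenerate zeros. Lemma~\ref{lm:count} then gives $1+\varepsilon w\ge3$ and $1-\varepsilon w\ge0$, a contradiction.

\smallskip\emph{Step 2: $\dot f_k=\tau_kf_k$ is uniformly bounded on compact sets.}
By Lemma~\ref{lm:max}, the functions $\phi_l,\phi_r$ of $\tau_k$ are locally uniformly bounded. This bounds the normal part of $\dot f_k$, and it remains to bound $\zeta_k$.

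Let $\chi$ be a continuous function with compact support on $\St$ whose translates sum to $1$, and let $\tau_k^0=\sum_\gamma\chi(\gamma^{-1}\cdot)\,c_k(\gamma)$. The 1-form $\ip{(\tau_k-\tau_k^0)f_k}{df_k}$ descends to $S$, so it has a zero. Thus $|\zeta_k|$ is bounded at some point of a fixed compact fundamental domain.

In an affine chart centered on $f$, the surfaces $f_k$ are graphs of convex functions $u_k\to u$ over a disk $D_{2\delta}$, with $|\nabla u_k|\le C_0$. By \eqref{eq:zeta}, the variation of $|\zeta_k|$ along a path is at most a constant times the lengths of its images under $y$ and $\nabla u_k$. Let $\epsilon=\delta/(3C_0)$. The map $y\mapsto y+\epsilon\nabla u_k$ is a diffeomorphism onto its image, and its differential dominates both $dy$ and $\epsilon\,d\nabla u_k$. Its image contains $D_{5\delta/3}$, which contains the image of $D_\delta$. Pulling back segments, we see that $|\zeta_k|$ has bounded oscillation on $D_\delta$. A chain of such disks concludes the step.

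\smallskip\emph{Step 3: the limit.}
We view a Killing field $\kappa$ as the 2-form $\kappa(U,V)=\ip{\kappa U}V$ on $\R^{2,2}$. In the chart above, $\zeta_k$ is a positive multiple of the 1-form with components $\tilde\zeta_{k,j}=\tau_k(F_k,\partial_jF_k)$. Since $d\tau_k\cdot F_k=0$,
\begin{equation}\label{eq:chart}
(\partial_i\tilde\zeta_{k,j})_{ij}=\tau_k(\partial_1F_k,\partial_2F_k)\,\Omega+\tau_k(F_k,E_0)\,D^2u_k,\qquad \Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
The same formula holds for $\tau_k-\kappa$. So all the maps $\tilde\zeta_k^\kappa$ have non-negative Jacobian.

By Step 2, $|\tau_k(F_k,E_0)|\le C$, so the maps $\tilde\zeta_k+C\nabla u_k$ are monotone and bounded. Along a subsequence their graphs converge to a subset of the graph of a maximal monotone operator. Such an operator is single-valued and differentiable almost everywhere, the first-order expansion holding for all its nearby values \cite{Mig,AA}. The same applies to $\partial u$. Consequently, at almost every $y_0$, $u$ is twice differentiable and there are a vector $\tilde\zeta$, a number $P$ and a symmetric matrix $Q$ such that
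\begin{equation}\label{eq:expand}
\limsup_{k\to\infty}\ \sup_{|y-y_0|\le\delta}\big|\tilde\zeta_k(y)-\tilde\zeta-(y-y_0)(P\Omega+Q)\big|=o(\delta).
\end{equation}
A similar expansion holds for $\nabla u_k$. Using countably many charts, we get a $\Gamma$-invariant set of full measure of such points in $\St$. We call them \emph{regular}, and fix one chart for each.

At a regular point $x$ the support normal $N(x)$ is unique. Let $\Pi_x=N(x)^\perp\subset\R^{2,2}$; it has the basis $F,\partial_1F,\partial_2F$. Define a 2-form $\tau_x$ on $\Pi_x$ by $\tau_x(F,\partial_jF)=\tilde\zeta_j$ and $\tau_x(\partial_1F,\partial_2F)=P$.

The expansion \eqref{eq:expand} holds for $\tilde\zeta_k^\kappa$ too. Its constant term is $(\tau_x-\kappa)(F,\partial_jF)$, and its linear term has determinant
$$\big(P-\kappa(\partial_1F,\partial_2F)\big)^2+\det\big(Q-\kappa(F,E_0)D^2u\big).$$
This number is non-negative for every $\kappa$, because maps with non-negative Jacobian have non-negative degree. The numbers $\kappa(\partial_1F,\partial_2F)$ and $\kappa(F,E_0)$ can be prescribed independently, so the second summand is always non-negative.

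Say that $\kappa$ \emph{fits at $x$} if $\tau_x-\kappa$ vanishes on $f(x)\wedge\Pi_x$. If moreover $\kappa|_{\Pi_x}\ne\tau_x$, the constant term is zero and the determinant is positive. A degree argument on a small disk then gives:
\begin{equation}\label{eq:stable}
\text{if $\kappa$ fits at $x$ and $\kappa|_{\Pi_x}\neq\tau_x$, then $\kappa$ is stable in every neighborhood of $x$.}
\end{equation}

\smallskip\emph{Step 4: three points.}
Let $x_1,x_2,x_3$ be regular points with distinct hyperplanes $\Pi_i$. Write $p_i=f(x_i)$ and $N_i=N(x_i)$. By \eqref{eq:global} and the uniqueness of their support planes, $\ip{N_i}{p_j}<0$ for $i\ne j$.

We claim that exactly one $\kappa$ fits at the three points. This means that the three planes $p_i\wedge\Pi_i$ are in direct sum in $\Lambda^2\R^{2,2}$. Pairing a relation $\sum s_ip_i=0$ with the $N_i$ shows that the three $s_i$ vanish or have pairwise opposite signs, which is impossible. So the $p_i$ are independent. If $\sum p_i\wedge v_i=0$ with $v_i\in\Pi_i$, Cartan's lemma gives $v_i=\sum_js_{ij}p_j$ with $s_{ij}=s_{ji}$. The same sign argument gives $s_{12}=s_{13}=s_{23}=0$, and the claim follows.

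Next, \emph{this $\kappa$ restricts to $\tau_{x_i}$ on $\Pi_i$ for each $i$}. Suppose that this fails for $i=3$. By \eqref{eq:stable}, $\kappa$ is stable in a small neighborhood $U_3$ of $x_3$. The 2-forms vanishing on $p_1\wedge\Pi_1$ and $p_2\wedge\Pi_2$ form a 2-dimensional space. Those among them which vanish on $\Pi_1$, or on $\Pi_2$, are the multiples of $\ip{N_1}\cdot\wedge\ip{N_2}\cdot$. Let $\kappa'$ be any other element of that space. For small generic $t$, the field $\kappa+t\kappa'$ is still stable in $U_3$, and \eqref{eq:stable} applies to it at $x_1$ and $x_2$. This contradicts Step 1.

\smallskip\emph{Step 5: conclusion.}
The normals at regular points span a $\rho$-invariant subspace of $\R^{2,2}$. If $\rho_l$ and $\rho_r$ are not conjugate, $\rho$ is Zariski dense and this subspace is $\R^{2,2}$. Otherwise we may assume that $\rho$ acts by conjugation, and the only proper non-zero invariant subspaces are $\R\cdot1$ and $\g$. The first is excluded because $f$ is not totally geodesic. The second is excluded because every point of a Fuchsian spacetime lies on a time-like geodesic through $1$, so that no support normal is orthogonal to $1$. Thus the normals span $\R^{2,2}$.

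In particular any two distinct hyperplanes $\Pi_x,\Pi_{x'}$ can be completed by a third, and Step 4 shows that $\tau_x=\tau_{x'}$ on $\Pi_x\cap\Pi_{x'}$. Choose regular points $x_1,\dots,x_4$ whose normals form a basis. Evaluating on the dual basis, we find a 2-form $\kappa$ which restricts to $\tau_{x_i}$ on each $\Pi_{x_i}$. For any regular $x$, the normal $N(x)$ and three of the $N(x_i)$ form a basis. The form $\tau_x-\kappa$ on the 3-dimensional space $\Pi_x$ vanishes on the three corresponding independent planes, so it is zero.

Hence at every regular point the tangential part of $\tau_kf_k$ converges to that of $\kappa f$. Passing to the limit in the automorphy relation, the Killing field $\kappa-\rho(\gamma)\cdot\kappa-c(\gamma)$ has zero tangential part at all regular points. It vanishes by the first claim of Step 4. So $c$ is a coboundary.
\end{proof}

\section{Two convex surfaces, and back to tilings}\label{sc:proofs}

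\subsection{Proof of Theorem~\ref{tm:two}}

Identify $\cT$ smoothly with $\R^{6g-6}$, where $g$ is the genus. The map $x\mapsto x^{-1}$ turns a past-convex surface into a future-convex one and exchanges $h_l$ with $h_r$. So, by Theorem~\ref{tm:one}, the solutions correspond bijectively, through their left metrics, to the zeros of
$$\Delta=\Psi_{d^+}-\Psi_{d^-}^{-1}.$$
Choose smooth metrics $d_k^\pm\to d^\pm$, and define $\Delta_k$ in the same way. The maps $\Delta_k$ are smooth by Theorem~\ref{tm:CS}, and they converge to $\Delta$ locally uniformly by Theorem~\ref{tm:one}. By Theorem~\ref{tm:PSS}, $\Delta_k$ has exactly one zero $h_k$. Call a zero of $\Delta$ \emph{flat} if both of its surfaces are totally geodesic.

\smallskip\emph{If $h$ is a non-flat zero of $\Delta$, then $h_k\to h$.}
We first show that there are a ball $U$ centered at $h$ and $\epsilon>0$ such that, for large $k$,
\begin{equation}\label{eq:unif}
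|d\Delta_k(v)|\ge\epsilon|v|\qquad\text{for all vectors $v$ tangent to }U .
\end{equation}
Otherwise, along a subsequence, there are points $h_k'\to h$ and unit vectors $v_k$ at $h_k'$ with $d\Delta_k(v_k)\to0$. Divide $v_k$ by $1+|d\Psi_{d_k^+}(v_k)|$. Along a further subsequence, the pairs
$$\big(v_k,\,d\Psi_{d_k^+}(v_k)\big)\qquad\text{and}\qquad\big(v_k,\,d\Psi_{d_k^-}^{-1}(v_k)\big)$$
then converge to the same non-zero limit.

Choose a smooth local section from $\cT$ to the space of representations. By Theorem~\ref{tm:CS}, the first pair defines a bending of a smooth surface $f_k$ with metric $d_k^+$. The second, with its entries exchanged, defines a bending of a smooth surface $g_k$ with metric $d_k^-$. By Proposition~\ref{pr:compact} and Theorem~\ref{tm:one}, these surfaces have locally bounded normals and converge to the two surfaces given by $h$. The cocycles converge to some $(c_l,c_r)$ and to $(c_r,c_l)$, which are not coboundaries. One of the two limit surfaces is not totally geodesic, so this contradicts Proposition~\ref{pr:trans}.

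By \eqref{eq:unif}, $\Delta_k$ is a local diffeomorphism on $U$. Since $\Delta_k(h)\to0$, for large $k$ the segment from $\Delta_k(h)$ to $0$ lifts to a path in $U$ starting at $h$, of length at most $|\Delta_k(h)|/\epsilon$. Its endpoint is $h_k$, so $h_k\to h$.

\smallskip\emph{Uniqueness.}
We have just seen that there is at most one non-flat zero. If $h$ is a flat zero, then $d^+$ and $d^-$ are hyperbolic and isotopic to $h$, so it is the only flat zero. In this case choose $d_k^\pm=\cos(1/k)\,d^\pm$. These metrics are induced on surfaces equidistant from the totally geodesic one in the Fuchsian spacetime of $h$. So $h_k=h$ for all $k$, and there is no non-flat zero.

\smallskip\emph{Existence.}
We follow the compactness argument of \cite{Tam}, which rests on three known facts.
\begin{enumerate}
\item The marked length spectrum of a smooth strongly convex Cauchy surface is at most that of the boundary component of the convex core facing it \cite{BMS,Tam}.
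\item Given $h_*\in\cT$ and $\epsilon>0$, the set of $m\in\cT$ with $\ell_m\ge\epsilon\,\ell_{h_*}$ on $\Gamma$ is compact \cite{PT}.
\item The map sending a spacetime to the two metrics on the boundary of its convex core is proper \cite{Dia}.
\end{enumerate}
The lifts of the $d_k^\pm$ are equivariantly quasi-isometric to $H^2$ with uniform constants, so $\ell_{d_k^\pm}\ge\epsilon\,\ell_{h_*}$ for some $\epsilon>0$. By (1), (2) and (3), the sequence $h_k$ is bounded. Any limit point is a zero of $\Delta$. \qed

\subsection{Proof of the corollaries}

The boundary components of the convex core are a future-convex and a past-convex Cauchy surface, with hyperbolic induced metrics \cite{Mes}. So Corollary~\ref{cr:mess} is a special case of Theorem~\ref{tm:two}.

For Corollary~\ref{cr:fuchs}, take $d^+=d^-=d$. Theorem~\ref{tm:two} says that $\Psi_d\circ\Psi_d$ has a unique fixed point $h$. Since $\Psi_d(h)$ is another one, $\Psi_d(h)=h$. So $\Psi_d$ has exactly one fixed point, and its fixed points are the Fuchsian solutions. \qed

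\subsection{Proof of Theorems H\ref{H1} and H\ref{H2}}\label{ssc:tilings}

We use the correspondence of \cite[Section 3.5]{FS}, with the two colors exchanged. It associates to a flippable tiling $T$ of $(S,h)$ an equivariant convex polyhedral surface, whose induced metric is the black metric of $T$. Up to an isometry of $AdS_3$, and possibly a change of orientation of $S$ that depends only on the type of $T$, this is a convex equivariant surface in our sense. Its left metric is $h$, and its right metric underlies the flip of $T$. The projection used in \cite{FS} is then the left Gauss map. The lifted black faces, white faces and edges of $T$ are the images under it of the faces, vertices and edges of the surface, taken with all their support normals.

Under the hypotheses of Theorem~H\ref{H1} we obtain two surfaces with the same left representation and, after reparameterization, the same induced metric. By Proposition~\ref{pr:unique} they differ by a right multiplication. This does not change the left Gauss map, so the tilings coincide.

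In Theorem~H\ref{H2}, let $d_1,d_2$ be the black metrics. Then $\Psi_{d_1}(h_1)=h_2$ and $\Psi_{d_2}(h_2)=h_1$. By Theorem~\ref{tm:two} these equations determine $h_1$ and $h_2$, and Theorem~H\ref{H1} then determines $T_1$ and $T_2$. \qed

\begin{thebibliography}{CHRT}

\bibitem[AA]{AA} G.~Alberti and L.~Ambrosio, \emph{A geometrical approach to monotone functions in $\R^n$}, Math. Z. 230 (1999).

\bibitem[AM]{AM} G.~Alberti and A.~Marchese, \emph{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. 26 (2016).

\bibitem[AFP]{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford Univ. Press, 2000.

\bibitem[Anz]{Anz} G.~Anzellotti, \emph{Pairings between measures and bounded functions and compensated compactness}, Ann. Mat. Pura Appl. 135 (1983).

\bibitem[BBZ]{BBZ} T.~Barbot, F.~B\'eguin and A.~Zeghib, \emph{Prescribing Gauss curvature of surfaces in 3-dimensional spacetimes, application to the Minkowski problem in the Minkowski space}, Ann. Inst. Fourier 61 (2011).

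\bibitem[BMS]{BMS} F.~Bonsante, G.~Mondello and J.-M.~Schlenker, \emph{A cyclic extension of the earthquake flow II}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[BS]{BS} F.~Bonsante and A.~Seppi, \emph{Anti-de Sitter geometry and Teichm\"uller theory}, arXiv:2004.14414.

\bibitem[CS]{CS} Q.~Chen and J.-M.~Schlenker, \emph{Convex surfaces with prescribed induced metrics in anti-de Sitter spacetimes}, arXiv:2405.01912.

\bibitem[CHRT]{CHRT} S.~Chowdhury, H.~Hu, M.~Romney and A.~Tsou, \emph{On CAT($\kappa$) surfaces}, arXiv:2309.13533.

\bibitem[Dia]{Dia} B.~Diallo, Appendix A to F.~Bonsante, J.~Danciger, S.~Maloni and J.-M.~Schlenker, \emph{The induced metric on the boundary of the convex hull of a quasicircle in hyperbolic and anti-de Sitter geometry}, Geom. Topol. 25 (2021).

\bibitem[DS]{DS} B.~Dular and J.-M.~Schlenker, \emph{Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core}, arXiv:2612.00396.

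\bibitem[Fil]{Fil} F.~Fillastre, \emph{Fuchsian polyhedra in Lorentzian space-forms}, Math. Ann. 350 (2011).

\bibitem[FS]{FS} F.~Fillastre and J.-M.~Schlenker, \emph{Flippable tilings of constant curvature surfaces}, Illinois J. Math. 56 (2012); arXiv:1012.1594.

\bibitem[KS]{KS} K.~Krasnov and J.-M.~Schlenker, \emph{Minimal surfaces and particles in 3-manifolds}, Geom. Dedicata 126 (2007).

\bibitem[Lab]{Lab} H.~Labeni, \emph{Realizing metrics of curvature $\le-1$ on closed surfaces in Fuchsian anti-de Sitter manifolds}, arXiv:1912.03123.

\bibitem[LS]{LS} F.~Labourie and J.-M.~Schlenker, \emph{Surfaces convexes fuchsiennes dans les espaces lorentziens \`a courbure constante}, Math. Ann. 316 (2000).

\bibitem[Mes]{Mes} G.~Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata 126 (2007).

\bibitem[Mig]{Mig} F.~Mignot, \emph{Contr\^ole dans les in\'equations variationelles elliptiques}, J. Funct. Anal. 22 (1976).

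\bibitem[PT]{PT} A.~Papadopoulos and G.~Th\'eret, \emph{On the topology defined by Thurston's asymmetric metric}, Math. Proc. Cambridge Philos. Soc. 142 (2007).

\bibitem[Pro]{Pro} R.~Prosanov, \emph{Polyhedral surfaces in anti-de Sitter (2+1)-spacetimes}, arXiv:2510.09313.

\bibitem[PSS]{PSS} R.~Prosanov, J.-M.~Schlenker and G.~A.~Smith, \emph{On $(2,1)$-dimensional anti-de Sitter spacetimes with convex boundary}, arXiv:2610.05506.

\bibitem[Tam]{Tam} A.~Tamburelli, \emph{Prescribing metrics on the boundary of anti-de Sitter 3-manifolds}, Int. Math. Res. Not. (2018).

\bibitem[Vek]{Vek} I.~N.~Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.

\end{thebibliography}

\end{document}
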